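\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\T}{\mathcal T}
\newcommand{\Rs}{\mathcal R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nK}[1]{[\![#1]\!]_K}

\title[Quadratic Schr\"odinger equations in the plane]{Global solutions and instability for quadratic Schr\"odinger equations and systems in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40, 35A01}
\keywords{Quadratic Schr\"odinger equation, normal form, critical scaling, scattering}

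\begin{document}

\begin{abstract}
We study small localized solutions of $\partial_tu=\frac i2\Delta u+\alpha u^2+\beta\bar u^2$ on $\R^2$. Like the Novikov--Veselov equation, this model has critical Sobolev index $-1$, and at the critical scale its perturbation series diverges logarithmically at every order. We show that the divergences add up to an ordinary differential equation for the mean in the variable $\log t$, and that this equation controls the solution as long as the mean is small. If $|\alpha|>|\beta|$, an open cone of means gives global scattering solutions with a universal profile of size $1/(t\log t)$. If $|\alpha|<|\beta|$, as in the Hamiltonian case, data of size $\eps$ whose mean avoids three rays leave the perturbative regime at time $\exp((\sigma_*+o(1))/\eps)$, with $\sigma_*$ explicit, while global solutions exist near each ray. The reduction holds for general quadratic systems with non-resonant masses.
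\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem and main results}
This paper concerns the equation
\begin{equation}\tag{NLS}\label{NLS}
\partial_tu=\tfrac i2\Delta u+\alpha u^2+\beta\bar u^2,\qquad u(1)=u_0,
\end{equation}
where $u(t):\R^2\to\C$ and $\alpha,\beta\in\C$. Placing the data at $t=1$ only simplifies formulas.

The scaling $u\mapsto\Lambda^2u(\Lambda^2t,\Lambda x)$ preserves the $\dot H^{-1}$ norm, the $L^1$ norm and the mean $\int u\,dx$. It acts on data exactly as the scaling of the Novikov--Veselov equation (NV) does. Chapouto, Correia and Ramos \cite{CCR} recently proved local well-posedness of NV in $H^s(\R^2)$ for all $s>-1$, without using integrability. They name the Schr\"odinger equation with nonlinearity $u^2$ \cite{BDS} as one of the few quadratic planar models with a comparable theory. They also identify what stops their method at the critical scale: the terms of every order diverge logarithmically at once.

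The same obstruction appears at large times. A linear wave with mean $\eps$ decays like $\eps/t$, and the $n$-th iterate of the quadratic term contributes about $\eps^{n+1}(\log t)^n$ to the mean. All orders are therefore equally large when $\log t\sim1/\eps$. For NV, inverse scattering reaches beyond this time: solutions are global when $-\Delta+u_0\ge0$ \cite{MP,NPT}, and the scattering transform has an inverse logarithmic singularity at the origin \cite{Music}. Our aim is to pass this time scale with no integrable structure at hand.

Small data theory for quadratic Schr\"odinger equations has a long history. In three dimensions, global existence for $u^2$ and $\bar u^2$ is known \cite{HN3,GMS3}. In the plane, the global results for the Cauchy problem in \cite{Delort,HN2,GMS2} weaken the nonlinearity at low frequency. In particular, Germain, Masmoudi and Shatah \cite{GMS2} treat $u^2$ and $\bar u^2$ with a multiplier that behaves like a derivative near the origin. For \eqref{NLS} itself, wave operators exist for final states whose Fourier transform vanishes at the origin \cite{MTT,ST}. The closest results to ours concern the analogous cubic problem on the line. There Hayashi and Naumkin \cite{HN1} found additional logarithmic decay under conditions on the mean, and Murphy and Pusateri \cite{MuPu} proved almost global existence. We know of no earlier theory for the Cauchy problem \eqref{NLS} with $\beta\ne0$ and nonzero mean that goes past $\log t\sim1/\eps$.

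Let $\Sigma=\{f\in H^2(\R^2):|x|^2f\in L^2\}$, and set
\[
g(s)=\frac1{2\pi i}\int u(e^s,x)\,dx,\qquad q(g)=\tfrac12\big(\alpha g^2-\beta\bar g^2\big).
\]
Given $\kappa>0$, let $S\in[0,\infty]$ be the supremum of those $s$ for which the solution exists on $[1,e^s]$ and $|g|<\kappa$ on $[0,s]$.

\begin{theorem}\label{thm:scalar}
Let $|\alpha|\ne|\beta|$ and let $\kappa>0$ be sufficiently small.

\smallskip\noindent{\rm(A)} If $\|u_0\|_\Sigma\le\kappa^2$, exactly one of the following holds.
\begin{itemize}
\item \emph{Escape:} $S<\infty$. The solution exists at $T=e^S$, and $T|u(T,0)|\ge\kappa/2$.
\item \emph{Logarithmic decay:} $S=\infty$ and $s\,g(s)\to\gamma_*$, where $\gamma_*\neq0$ and $q(\gamma_*)=-\gamma_*$.
\item \emph{Fast decay:} $S=\infty$ and $|g(\log t)|\les t^{-1/16}$.
\end{itemize}
In the last two cases $u$ is global, $\|u(t)\|_{L^\infty}\les\kappa/t$, and $u(t)-e^{it\Delta/2}u^+\to0$ in $L^2$ for some $u^+$. In the case of logarithmic decay,
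\[
u(t,x)=\frac{\gamma_*+o(1)}{t\log t}\,e^{i|x|^2/2t}\quad(t\to\infty,\ |x|\les\sqrt t),\qquad
\widehat{u^+}(\xi)=\frac{\pi i\gamma_*+o(1)}{\log(1/|\xi|)}\quad(\xi\to0).
\]

\noindent{\rm(B)} Let $\|f\|_\Sigma=1$ and $\gamma=\frac1{2\pi i}\int f\ne0$. Let $\Gamma$ be the solution of $\Gamma'=q(\Gamma)$, $\Gamma(0)=\gamma$, with maximal interval $[0,\sigma_*)$. The following holds for all sufficiently small $\eps>0$.
\begin{enumerate}
\item[(i)] Suppose $|\alpha|>|\beta|$. There is a nonempty open cone $\mathcal C\subset\C$, depending only on $\alpha,\beta$, such that for $\gamma\in\mathcal C$ the solution with $u_0=\eps f$ has logarithmic decay. If $|\alpha|>3|\beta|$, then $\mathcal C$ is the complement of a ray.
\item[(ii)] Suppose $|\alpha|<|\beta|$. Then $q(\gamma_*)=-\gamma_*$ has exactly three nonzero roots. If $\gamma$ lies on none of the rays $\R_+\gamma_*$, then $\sigma_*<\infty$, the solution with $u_0=\eps f$ escapes, and $\eps\log T\to\sigma_*$ as $\eps\to0$. Moreover, for every $\gamma\ne0$ and each of the three roots there is $\vartheta\in\R$ such that the solution with $u_0=\eps e^{i\vartheta}f$ has logarithmic decay with that root.
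\end{enumerate}
\end{theorem}

Theorem \ref{thm:scalar} follows from a general reduction for systems
\begin{equation}\label{sys}
\partial_tu_j=\frac i{2m_j}\Delta u_j+\sum_{k,l=1}^Jc_j^{kl}u_ku_l,\qquad j=1,\dots,J,
\end{equation}
with $m_j\in\R\setminus\{0\}$ and $c_j^{kl}=c_j^{lk}\in\C$. Complex conjugates are included as components of negative mass. We assume
\begin{align}
c_j^{kl}\ne0&\ \Longrightarrow\ m_k+m_l\notin\{0,m_j\},\tag{H1}\label{H1}\\
c_j^{kl}c_l^{pr}\ne0&\ \Longrightarrow\ m_k+m_p+m_r\ne0.\tag{H2}\label{H2}
\end{align}
Define
\[
g_j(s)=\frac{m_j}{2\pi i}\int u_j(e^s,x)\,dx,\qquad q_j(g)=\sum_{k,l}\frac{m_j\,c_j^{kl}}{m_k+m_l}\,g_kg_l,
\]
where the sum runs over $c_j^{kl}\neq0$, and define $S$ as before. Equation \eqref{NLS} is the system for $(u,\bar u)$, with masses $(1,-1)$. It satisfies \eqref{H1} and \eqref{H2}, and the two definitions of $g$ and $q$ agree.

\begin{theorem}\label{thm:sys}
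Assume \eqref{H1} and \eqref{H2}. There is $\kappa_0>0$ such that the following holds whenever $0<\kappa\le\kappa_0$ and $\|u_0\|_\Sigma\le\eps\le\kappa^2$, with constants depending only on the system. Put $\delta(s)=|g(s)|^2+\eps e^{-s/8}$. For $s=\log t\in[0,S)$,
\begin{align}
|g'(s)-q(g(s))|&\les\big(|g(s)|+\eps e^{-s/8}\big)\delta(s),\label{ode}\\
\|u(t)\|_{L^\infty}&\les t^{-1}\big(\eps+\textstyle\sup_{[0,s]}|g|\big),\label{decay}\\
\big|u_j(t,x)-t^{-1}g_j(s)e^{im_j|x|^2/2t}\big|&\les t^{-1}\delta(s)\jb{x/\sqrt t}^{1/2}.\label{profile}
\end{align}
If $S<\infty$, the solution extends past $e^S$ and $|g(S)|=\kappa$. If $S=\infty$, there is $u^+\in L^2$ such that
\begin{equation}\label{scat}
\|u_j(t)-e^{it\Delta/2m_j}u_j^+\|_{L^2}\les t^{-1/2}\delta^*(\log t),\qquad
\Big|\widehat{u_j^+}(\xi)-\frac{2\pi i}{m_j}g_j(s_\xi)\Big|\les\delta^*(s_\xi).
\end{equation}
Here $\delta^*(s)=\sup_{[s,\infty)}\delta$, $0<|\xi|\le1$, and $s_\xi=2\log(1/|\xi|)$.
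\end{theorem}

Rescaling an escaping solution brings us back to the critical regularity. For this model the logarithmic divergences are a real obstruction, even if the solution is only measured as a distribution.

\begin{corollary}\label{cor:crit}
Let $|\alpha|\ne|\beta|$ and $t_0>0$. There are Schwartz data tending to $0$ in $H^{-1}\cap L^1$ whose solutions of \eqref{NLS} exist on $[1,1+t_0]$ and do not tend to $0$ in $\mathcal D'(\R^2)$ at time $1+t_0$.
\end{corollary}

Ill-posedness in $H^{-1}$ itself was proved by Iwabuchi and Ogawa \cite{IO}. The new features here are the fixed time and the weak target topology. Our last application is to the system of second harmonic generation \cite{HLN,HOT}.

\begin{corollary}\label{cor:shg}
Let $0<m_1<m_2$ and $m_2\ne2m_1$. Solutions of
\[
i\partial_tu_1+\tfrac1{2m_1}\Delta u_1=\bar u_1u_2,\qquad i\partial_tu_2+\tfrac1{2m_2}\Delta u_2=u_1^2
\]
with $\|u_0\|_\Sigma\le\eps\ll1$ satisfy $\|u(t)\|_{L^\infty}\les\eps/t$ for $1\le t\le\exp(c\eps^{-2})$.
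\end{corollary}

\begin{remark}
Some hypothesis like \eqref{H1} is needed. The nonlinearity $|u|^2$ has total mass zero and causes small data blow-up \cite{IW}. Mass resonance, $m_k+m_l=m_j$, produces long-range effects at all frequencies \cite{HLN}.
\end{remark}

\begin{remark}
We do not prove that an escaping solution blows up, only that it reaches a size independent of $\eps$ in a scale-invariant norm. We do not prove that the phases in Theorem \ref{thm:scalar}(B)(ii) are unique. The case $|\alpha|=|\beta|$ is covered only by Theorem \ref{thm:sys}. We prove nothing about NV itself.
\end{remark}

\subsection{Overview of the method}
In self-similar variables \eqref{sys} becomes autonomous. The linear flow fixes the constants and contracts $\dot H^{3/2}\cap\dot H^2$ at an exponential rate. One therefore expects the constants to behave like a center manifold, as in the theory of critical heat equations \cite{BKL,Wayne}.

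There is no smoothing to support this picture. The nonlinearity carries factors $e^{i\mu|y|^2/2}$, so estimating it in $\dot H^2$ costs a weight $|y|^2$ on functions that do not decay. We remove this loss with a normal form in the sense of Shatah \cite{Shatah}, carried out in physical space. As in \cite{CCR}, the normal form is applied only in a bad region. Here that region consists of the frequencies below $|y|$, and the higher frequencies pay for the weight by themselves. Dividing by $|y|^2$ resembles the corrections used for the final state problem in \cite{MTT,ST}, and the frequency cutoff prevents a loss of derivatives. Two quadratic steps and one cubic step suffice.

The remaining difficulty is that the amplitude at large $|y|$ remembers the whole history of the mean. We bound it along characteristics. It enters the contracting estimate only as a small coefficient, and it does not enter the equation for the mean.

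\subsection{Organization and notation}
Section \ref{sec:prelim} derives the normal form equation, Section \ref{sec:multi} estimates it, and Section \ref{sec:proof} proves the results above.

We write $X\les Y$ for $X\le CY$, and $\jb y=(1+|y|^2)^{1/2}$. The Fourier transform is $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. Vectors are measured by $|g|^2=J^{-1}\sum|g_j|^2$, so that $|(g,\bar g)|=|g|$. Throughout, $\phi(y)=|y|^2/2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Self-similar variables}
The space $\Sigma$ embeds in $L^1\cap L^\infty$, and
\[
\||y|\nabla f\|_2\les\|f\|_\Sigma,\qquad\|fh\|_\Sigma\les\|f\|_\infty\|h\|_\Sigma+\|f\|_\Sigma\|h\|_\infty.
\]
The operators $e^{i\tau\Delta}$ and $e^{i\tau\phi}$ form strongly continuous groups on $\Sigma$. Hence \eqref{sys} has a unique maximal solution in $C_t\Sigma\cap C^1_tL^2$. It depends continuously on the data, and it continues as long as $\|u\|_\infty$ stays bounded.

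Put $s=\log t$, $y=x/\sqrt t$ and $u_j=t^{-1}e^{im_j\phi(y)}w_j(s,y)$. Then \eqref{sys} becomes
\begin{equation}\label{weq}
Lw=Q(w,w),
\end{equation}
where
\[
L_j=\partial_s+\tfrac12y\cdot\nabla-\tfrac i{2m_j}\Delta,\qquad Q_j(w,w')=\sum_{k,l}c_j^{kl}e^{i(m_k+m_l-m_j)\phi}w_kw'_l.
\]
The free flow preserves the mean, so Duhamel's formula in $\Sigma$ gives
\begin{equation}\label{mean}
g_j=\frac{m_j}{2\pi i}\int e^{im_j\phi}w_j\,dy,\qquad g_j'=\frac{m_j}{2\pi i}\int e^{im_j\phi}Q_j(w,w)\,dy.
\end{equation}
A direct computation shows that, for $\mu\in\R$,
\begin{equation}\label{conj}
e^{-i\mu\phi}L_j(e^{i\mu\phi}F)=\frac{i\mu(\mu+m_j)}{2m_j}|y|^2F+\frac\mu{m_j}(y\cdot\nabla F+F)+L_jF.
\end{equation}

\subsection{Terms and their types}
Let $K$ run over $2,4,8,\dots$, and let $\Omega_K=\{K/2\le|y|\le2K\}$. Take a standard dyadic partition $1=\psi_1+\sum_K\psi_K$, with $\psi_K$ supported in $\Omega_K$ and $\psi_1$ in $\{|y|\le2\}$.

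A \emph{kernel} is a function $\chi\in C_c^\infty(\{|y|<1/4\})$, and we write $\chi_K=K^2\chi(K\,\cdot)$. Fix a radial kernel $\chi^0$ of integral one, and set
\[
v^K=\chi^0_K*v,\qquad e^K=v-v^K.
\]

\begin{definition}\rm
A \emph{term} of type $(d,\nu)$ and degree $p\ge2$ in the $j$-th component is an expression $\T=\sum_K\T_K$ with
\[
\T_K=e^{i(M-m_j)\phi}\,a_K\prod_{r=1}^p\partial^{\mathbf n_r}\big(\chi^r_K*v_{k_r}\big),\qquad M=\sum_rm_{k_r},\qquad\sum_r|\mathbf n_r|=d.
\]
Here the $\chi^r$ are kernels, and $a_K$ is independent of $s$, is supported in $\Omega_K$, and satisfies $|\nabla^\ell a_K|\le C_\ell K^{-\nu-\ell}$ for all $\ell$. We call $M$ the \emph{mass} of $\T$. The term is \emph{good} if
\[
d=0,\ \nu\ge4,\qquad\text{or}\qquad d=1,\ \nu\ge3,\qquad\text{or}\qquad2\le d\le\nu.
\]
\end{definition}

If $M\notin\{0,m_j\}$, let $\T^\sharp$ be obtained from $\T$ by multiplying $a_K$ by
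\[
\frac{2m_j}{iM(M-m_j)|y|^2}.
\]
It has type $(d,\nu+2)$. We extend $\sharp$ linearly to finite sums of terms. We write $d\T(v)h$ for the derivative of $\T$ at $v$ in the direction $h$.

\begin{lemma}\label{lem:ibp}
Let $\T$ have type $(d,\nu)$ and mass $M\notin\{0,m_j\}$. For $v\in C_s\Sigma\cap C_s^1L^2$,
\[
L_j\T^\sharp=\T+\T^\flat+d\T^\sharp(v)Lv,
\]
where $\T^\flat$ is a finite sum of terms of mass $M$ and of types $(d+1,\nu+1)$, $(d,\nu+2)$ and $(d+2,\nu+2)$.
\end{lemma}

\begin{proof}
Apply \eqref{conj} with $\mu=M-m_j$. The first summand gives $\T$. The second gives types $(d+1,\nu+1)$ and $(d,\nu+2)$. In the third, the Laplacian gives types $(d,\nu+4)$, $(d+1,\nu+3)$ and $(d+2,\nu+2)$, and $y\cdot\nabla$ acting on the coefficient gives type $(d,\nu+2)$. On each of the remaining factors we use
\begin{align*}
(\partial_s+\tfrac12y\cdot\nabla)\partial^{\mathbf n}(\chi_K*v_k)
={}&\partial^{\mathbf n}\Big(\chi_K*\big(L_kv_k+\tfrac i{2m_k}\Delta v_k\big)\Big)-\tfrac{|\mathbf n|}2\partial^{\mathbf n}(\chi_K*v_k)\\
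&+\tfrac1{2K}\sum_{a=1}^2\partial^{\mathbf n}\partial_a\big((y_a\chi)_K*v_k\big).
\end{align*}
This produces $d\T^\sharp(v)Lv$ and types $(d+2,\nu+2)$, $(d,\nu+2)$ and $(d+1,\nu+3)$. A term of type $(d,\nu)$ also has every type $(d,\nu')$ with $\nu'\le\nu$, so the lemma follows.
\end{proof}

\subsection{Deriving the normal form equation}
We start from
\[
\T_0=\sum_K\psi_KQ(v^K,v^K),
\]
a sum of terms of type $(0,0)$. By \eqref{H1}, $\T_0^\sharp$ is defined. By Lemma \ref{lem:ibp}, $\T_0^\flat=-\T_1+\text{good terms}$, where $\T_1$ collects terms of types $(1,1)$ and $(0,2)$. These have the same masses as those of $\T_0$, so $\T_1^\sharp$ is defined, and $\T_1^\flat$ is good.

Next, $2\sum_KQ(v^K,(\T_0^\sharp)_K)$ is a sum of cubic terms of type $(0,2)$, whose masses are nonzero by \eqref{H2}. Write it as $\T_{\rm res}+\T_2$, where $\T_{\rm res}$ collects the terms with $M=m_j$. Then $\T_2^\sharp$ is defined and $\T_2^\flat$ is good. Set
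\begin{equation}\label{N}
N(v)=\T_0^\sharp+\T_1^\sharp+\T_2^\sharp=\sum_KN_K.
\end{equation}
The terms of $\T_0^\sharp$ have type $(0,2)$. All other terms of $N$ have type $(1,3)$ or $(0,4)$.

\begin{proposition}\label{prop:nf}
Suppose that $v\in C_s\Sigma\cap C^1_sL^2$ and that $w=v+N(v)$ solves \eqref{weq}. Then $\Rs=Lv$ satisfies
\begin{equation}\label{nf}
\Rs+dN(v)\Rs=E,
\end{equation}
where, up to a finite sum of good terms,
\begin{equation}\label{E}
\begin{aligned}
E={}&\psi_1Q(v,v)+\sum_K\psi_K\big(2Q(v^K,e^K)+Q(e^K,e^K)\big)\\
&+2\sum_KQ(e^K,N_K)+Q(N,N)+\T_{\rm res}.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:ibp} gives $LN=\T_0+\T_2+dN(v)\Rs$, up to good terms. Expand
\[
Q(w,w)=Q(v,v)+2Q(v,N)+Q(N,N),
\]
and insert $v=v^K+e^K$ in the $K$-th piece of the first two summands. The first summand yields $\T_0$. In the second, $2\sum_KQ(v^K,N_K)$ equals $\T_{\rm res}+\T_2$ plus terms of types $(1,3)$ and $(0,4)$, which are good. Subtracting $LN$ gives \eqref{nf}.
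\end{proof}

\section{Functional setting and multilinear estimates}\label{sec:multi}

In this section the time is fixed and $v\in\Sigma$. We use the quantities
\[
\rho=\|v\|_{\dot H^{3/2}}+\|v\|_{\dot H^2},\qquad\lambda=\|v\|_\infty+\rho,\qquad\eta=|v(0)|+\rho,\qquad D=|v(0)|^2+\lambda\rho,
\]
where $v(0)$ is the value at $y=0$. We assume $\lambda\le1$. The Sobolev and Morrey inequalities give
\begin{equation}\label{morrey}
\|\nabla v\|_4\les\rho,\qquad|v(y)-v(0)|\les\rho|y|^{1/2}.
\end{equation}
Let $\Omega_K'$ be the $\frac14$-neighborhood of $\Omega_K$. On $\Omega_K'$ we have $|v|\les b_K$, where
\[
b_K=\min\big(\lambda,\ |v(0)|+\rho K^{1/2}\big).
\]
Since $b_K^2\le b_K|v(0)|+\lambda\rho K^{1/2}$, and by H\"older's inequality,
\begin{equation}\label{bK}
b_K\le\eta K^{1/2},\qquad b_K^2\les DK^{1/2},\qquad\|\nabla v\|_{L^2(\Omega_K')}\les\rho K^{1/2},\qquad\|\nabla v\|_{L^1(\Omega_K')}\les\rho K^{3/2}.
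\end{equation}
We also set
\[
c_K=\lambda\|\nabla^2v\|_{L^2(\Omega_K')}+\|\nabla v\|_{L^4(\Omega_K')}^2,\qquad\text{so that}\qquad\|c_K\|_{\ell^2}\les\lambda\rho.
\]

For $F_K$ supported in $\Omega_K$, put $\nK{F_K}=\sum_{\ell=0}^2K^{2-\ell}\|\nabla^\ell F_K\|_2$. Then
\[
\Big\|\sum_KF_K\Big\|_\Sigma^2\les\sum_K\nK{F_K}^2.
\]
Multiplication by a function $H$ with $|\nabla^\ell H|\les K^\ell$ on $\Omega_K$ for $\ell\le2$ is bounded for $\nK{\cdot}$. This applies to $H=e^{i\mu\phi}$. A derivative of $\chi_K*v$ may be put on the kernel at the cost of a factor $K$.

\begin{lemma}\label{lem:N}
For $\ell\le2$ we have $|\nabla^\ell N_K|\les K^{\ell-2}b_K^2$. Moreover, whenever $\|v\|_\infty\le1$,
\begin{equation}\label{dN}
\|dN(v)h\|_\Sigma\les\|v\|_\infty\|h\|_2,\qquad\|dN(v)h\|_\infty\les\|v\|_\infty\|h\|_\infty,
\end{equation}
and $dN(v):L^2\to\Sigma$ depends continuously on $v\in L^\infty$.
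\end{lemma}

\begin{proof}
Every term of $N$ has $\nu\ge d+2$ and degree $2$ or $3$. Put all derivatives on the kernels, use Young's inequality, and use the bounded overlap of the sets $\Omega_K'$.
\end{proof}

The error $E$ is measured in the norm $\|F\|_Z=\|\jb y^{1/4}F\|_2+\|\nabla^2F\|_2$. Note that $\Sigma\subset Z\subset H^2$.

\begin{proposition}\label{prop:E}
We have $\|E\|_Z\les D$.
\end{proposition}

\begin{proof}
\emph{Step 1. Good terms.} Let $\T$ have type $(d,\nu)$. Then $\nK{\T_K}$ is bounded by $K^{2-\nu}$ times the $L^2(\Omega_K)$ norms of finitely many products $\Pi$ of the same shape as the product in $\T_K$, with modified kernels. By \eqref{bK},
\[
\|\Pi\|_{L^2(\Omega_K)}\les
\begin{cases}
Kb_K^2\les DK^{3/2},&d=0,\\
\lambda\rho K^{1/2},&d=1,\\
K^{d-2}c_K,&d\ge2.
\end{cases}
\]
For $d\ge2$ we keep two derivatives on $v$ and put the others on the kernels. The two parts of $c_K$ correspond to these two derivatives falling on one factor or on two. For a good term we obtain $\nK{\T_K}\les DK^{-1/2}+c_K$, and so $\|\T\|_\Sigma\les D$.

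\emph{Step 2. The resonant terms.} The terms of $\T_{\rm res}$ have type $(0,2)$ and no oscillating factor. Hence $\nabla^2\T_{\rm res}$ is a sum of terms of types $(2,2)$, $(1,3)$ and $(0,4)$, which are good. Also
\[
\|\jb y^{1/4}(\T_{\rm res})_K\|_2\les K^{1/4-2}\cdot DK^{3/2}=DK^{-1/4}.
\]

\emph{Step 3. Terms containing $e^K$.} The kernel $\chi^0$ has integral one and vanishing first moments. Taylor's formula therefore gives
\[
\|\nabla^\ell e^K\|_{L^2(\Omega_K)}\les K^{\ell-2}\|\nabla^2v\|_{L^2(\Omega_K')},\qquad\ell\le2.
\]
The functions $H=\psi_Kv^K$ and $H=N_K$ satisfy $|\nabla^\ell H|\les\lambda K^\ell$. Thus $\nK{\psi_KQ(v^K,e^K)}$ and $\nK{Q(e^K,N_K)}$ are $O(c_K)$. The same bound holds for $\nK{\psi_KQ(e^K,e^K)}$. There we use $|e^K|\les\lambda$ on an undifferentiated factor, and $L^4\times L^4$ when both factors are differentiated.

\emph{Step 4. The remaining terms.} On $\{|y|\le2\}$ we have $|v|\les\eta$, so $\|\psi_1Q(v,v)\|_\Sigma\les\eta^2\les D$. Finally, Lemma \ref{lem:N} and \eqref{bK} give
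\[
|\nabla^\ell Q(N,N)|\les\jb y^{\ell-4}\cdot D\jb y^{1/2},\qquad\ell\le2.
\]
Since $\jb y^{-3/2}\in L^2(\R^2)$, we get $\|Q(N,N)\|_\Sigma\les D$.
\end{proof}

The next estimate extracts the equation for the mean. The quantity $\lambda$ does not appear in it.

\begin{proposition}\label{prop:mean}
With $w=v+N(v)$,
\[
\Big|\int e^{im_j\phi}N_j\Big|\les\eta^2,\qquad
\Big|\frac{m_j}{2\pi i}\int e^{im_j\phi}Q_j(w,w)-q_j(v(0))\Big|\les\eta\rho+\eta^3.
\]
\end{proposition}

\begin{proof}
We integrate by parts by means of $e^{iM\phi}=(iM|y|^2)^{-1}y\cdot\nabla e^{iM\phi}$, for $M\neq0$.

\emph{Step 1. The main term.} Let $M=m_k+m_l\ne0$ and $F=v_kv_l-v_k(0)v_l(0)$. By \eqref{morrey} and \eqref{bK}, the $L^1(\Omega_K)$ norms of $F$, $\nabla F$ and $\nabla^2F$ are bounded by $\eta\rho$ times $K^3$, $K^2$ and $K^{3/2}$ respectively. Two integrations by parts give
\[
\Big|\int e^{iM\phi}\psi_KF\Big|\les\sum_{\ell=0}^2K^{\ell-4}\|\nabla^\ell F\|_{L^1(\Omega_K)}\les\eta\rho K^{-1/2}.
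\]
Also $\int|\psi_1F|\les\eta\rho$. The dyadic partial sums of the Fresnel integral $\int e^{iM\phi}$ converge to $2\pi i/M$. Hence
\[
\int e^{iM\phi}v_kv_l=\frac{2\pi i}Mv_k(0)v_l(0)+O(\eta\rho),
\]
and the contribution of $Q_j(v,v)$ is $q_j(v(0))+O(\eta\rho)$.

\emph{Step 2. Terms linear in $N$.} Consider $\int e^{im_j\phi}\T$, where $\T$ has degree $p$ and one of its factors may be an unmollified $v$. Put $p'=\min(p,3)$. By \eqref{bK}, the $K$-th piece is bounded by
\begin{align*}
K^{-2}b_K^p&\les\eta^{p'}K^{-1/2}&&\text{for type }(0,4),\\
K^{-3/2}\rho\,b_K^{p-1}&\les\eta^{p'}K^{-1/2}&&\text{for type }(1,3).
\end{align*}
For type $(0,2)$ and nonzero mass, one integration by parts reduces the integral to these two types. The terms of type $(0,2)$ in $N$ and in $Q(v,N)$ have nonzero mass, by \eqref{H1} and \eqref{H2}. So $N$ contributes $O(\eta^2)$, and $Q(v,N)$ contributes $O(\eta^3)$.

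\emph{Step 3.} Lemma \ref{lem:N} and \eqref{bK} give $|Q(N,N)|\les\eta^3\jb y^{-5/2}$, which is integrable.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:sys}}
We choose a small constant $\lambda_0$ first, and then $\kappa_0\ll\lambda_0$. The implicit constants depend on neither.

\emph{Step 1. The change of unknown.} Let $w\in\Sigma$ with $\|w\|_\infty\le\lambda_0$. By \eqref{dN}, the map $v\mapsto w-N(v)$ is a contraction for both norms on the set
\[
\{\|v\|_\infty\le2\|w\|_\infty,\ \|v\|_2\le2\|w\|_2\}.
\]
Its fixed point satisfies $\|v\|_\Sigma\les\|w\|_\Sigma$ and depends continuously on $w\in\Sigma$. If $w\in C_s\Sigma\cap C_s^1L^2$, then so is $v$. Indeed, $I+dN(v)$ is invertible on $L^2$ and continuous in $v\in L^\infty$.

Initially $\lambda\les\eps$. Let $[0,S_1)$ be the largest subinterval of $[0,S)$ on which $\|w\|_\infty<\lambda_0$ and $\rho<\lambda_0$. We work on this interval, where $\lambda\le3\lambda_0$. Since $\Rs\in L^2$, equations \eqref{nf}, \eqref{dN} and Proposition \ref{prop:E} give first $\|\Rs\|_2\les D$ and then
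\begin{equation}\label{R}
\|\Rs\|_Z\les D.
\end{equation}

\emph{Step 2. The profile.} Put $z_j=e^{i\Delta/2m_j}v_j$ and $\widetilde\Rs_j=e^{i\Delta/2m_j}\Rs_j$. Since $[\Delta,y\cdot\nabla]=2\Delta$, we have $(\partial_s+\frac12y\cdot\nabla)z=\widetilde\Rs$. Thus
\begin{equation}\label{char}
z(s,y)=z\big(s_0,e^{(s_0-s)/2}y\big)+\int_{s_0}^s\widetilde\Rs\big(s',e^{(s'-s)/2}y\big)\,ds'.
\end{equation}
The functions $z$ and $v$ have the same homogeneous Sobolev norms. By the Cauchy--Schwarz inequality,
\begin{equation}\label{zv}
\|z-v\|_\infty\les\int\min(1,|\xi|^2)|\hat v(\xi)|\,d\xi\les\rho.
\end{equation}
The operator $e^{i\Delta/2m_j}$ is bounded on $L^2$ and on $H^1\cap\jb y^{-1}L^2$. By interpolation it is bounded on $H^{1/4}\cap\jb y^{-1/4}L^2$, and hence on $Z$. We apply the inequality $\|F\|_\infty^2\les\|F\|_2\|F\|_{H^2}$ on unit balls and use \eqref{R}. This gives
\begin{equation}\label{Rt}
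\|\widetilde\Rs\|_{H^2}\les D,\qquad|\widetilde\Rs(s,y)|\les D(s)\jb y^{-1/8}.
\end{equation}

\emph{Step 3. The mean and the contracting norm.} The value of $z_j$ at the origin is $\frac{m_j}{2\pi i}\int e^{im_j\phi}v_j$. So \eqref{mean}, \eqref{zv} and Proposition \ref{prop:mean} yield
\begin{equation}\label{gv}
|g(s)-v(s,0)|\les\rho+\eta^2.
\end{equation}
As $\eta$ is small, it follows that $\eta\sim|g|+\rho$ and $D\les|g|^2+\lambda\rho$. Using \eqref{mean} and Proposition \ref{prop:mean} once more,
\begin{equation}\label{g}
|g'-q(g)|\les(|g|+\rho)(|g|^2+\rho).
\end{equation}

The dilation $y\mapsto e^{-\tau/2}y$ multiplies the $\dot H^a$ norm by $e^{-(a-1)\tau/2}$. We take $a=3/2$ and $a=2$ in \eqref{char}. With $\rho'$ denoting the upper right Dini derivative, and for $\lambda_0$ small,
\[
\rho'\le-\tfrac14\rho+C_1(|g|^2+\lambda\rho)\le-\tfrac15\rho+C_1|g|^2.
\]
By \eqref{g}, $|(|g|^2)'|\les\kappa(|g|^2+\rho)$. Hence, for $\kappa$ small, the function $Y=\rho-16C_1|g|^2$ satisfies
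\[
Y'\le-\tfrac18\rho+2C_1|g|^2=-\tfrac18Y.
\]
Since $Y(0)\les\eps$, we conclude that
\begin{equation}\label{rho}
\rho+D\les\delta.
\end{equation}
Now \eqref{ode} follows from \eqref{g}. Lemma \ref{lem:N} and \eqref{bK} give $|N|\les D\jb y^{-3/2}$. Together with \eqref{morrey} and \eqref{gv}, this proves \eqref{profile}.

\emph{Step 4. The uniform bound.} For $|y|\le1$, \eqref{morrey} and \eqref{zv} give $|z(s,y)|\les\eta(s)$. For $|y|>1$, use \eqref{char} with $s_0=\max(0,s-2\log|y|)$. The first summand is $O(\eta(s_0))$ if $s_0>0$, and $O(\eps)$ if $s_0=0$. In the integral, $|e^{(s'-s)/2}y|\ge e^{(s'-s_0)/2}$, so by \eqref{Rt} the integral is $O(\sup_{[0,s]}D)$. With \eqref{zv} and \eqref{rho} we get
\[
\|w(s)\|_\infty+\rho(s)\les\eps+\textstyle\sup_{[0,s]}|g|\les\kappa.
\]
Since $\kappa\ll\lambda_0$, continuity forces $S_1=S$, and \eqref{decay} is proved. If $S<\infty$, the solution extends past $e^S$ because it is bounded. Then $|g(S)|=\kappa$ by the definition of $S$.

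\emph{Step 5. Scattering.} Let $S=\infty$ and $\tilde u_j=t^{-1}e^{im_j\phi}v_j$. Then
\[
\|u_j-\tilde u_j\|_{L^2_x}=t^{-1/2}\|N_j\|_{L^2_y}\les t^{-1/2}D.
\]
Completing the square in the Fourier transform gives
\[
e^{it|\xi|^2/2m_j}\,\widehat{\tilde u_j}(t,\xi)=\frac{2\pi i}{m_j}\,z_j\big(s,e^{s/2}\xi/m_j\big).
\]
The $s$-derivative of the right side is $\frac{2\pi i}{m_j}\widetilde\Rs_j(s,e^{s/2}\xi/m_j)$, whose $L^2_\xi$ norm is $O(e^{-s/2}D)$. The right side therefore has a limit $\widehat{u_j^+}$ in $L^2$, and the first bound in \eqref{scat} holds.

For the second bound, integrate the same derivative over $[s_\xi,\infty)$ and use the pointwise estimate in \eqref{Rt}. At time $s_\xi$ the argument of $z_j$ has modulus $1/|m_j|$. So $z_j=g_j(s_\xi)+O(\delta(s_\xi))$ there, by \eqref{morrey}, \eqref{zv} and \eqref{gv}. \qed

\subsection{The planar dynamics}
We return to \eqref{NLS} with $|\alpha|\ne|\beta|$. Define real functions $A$ and $B$ by
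\[
A(\theta)+iB(\theta)=e^{-i\theta}q(e^{i\theta})=\tfrac12\big(\alpha e^{i\theta}-\beta e^{-3i\theta}\big)\ne0.
\]
Both change sign under $\theta\mapsto\theta+\pi$, and $B$ has finitely many zeros on the circle.

A zero $\theta_*$ of $B$ is \emph{incoming} if $A(\theta_*)<0$, and \emph{outgoing} if $A(\theta_*)>0$. It is \emph{attracting} if $B$ passes from positive to negative there, and \emph{repelling} if $B$ passes from negative to positive. The nonzero roots of $q(\gamma_*)=-\gamma_*$ are the numbers $\gamma_*=e^{i\theta_*}/|A(\theta_*)|$ with $\theta_*$ incoming.

\begin{lemma}\label{lem:geom}
If $|\alpha|>|\beta|$, some incoming zero is attracting. If $|\alpha|>3|\beta|$, there are exactly two zeros. If $|\alpha|<|\beta|$, there are six zeros: three that are incoming and repelling, and three that are outgoing and attracting.
\end{lemma}

\begin{proof}
Let $\omega(\theta)$ be a continuous argument of $A+iB$. It is real analytic. Its degree is $1$ if $|\alpha|>|\beta|$, and $-3$ if $|\alpha|<|\beta|$. In the first case $\omega$ crosses an odd multiple of $\pi$ upwards, which gives an attracting incoming zero. Next,
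\[
\omega'=\operatorname{Re}\frac{\alpha e^{4i\theta}+3\beta}{\alpha e^{4i\theta}-\beta}.
\]
We use $\operatorname{Re}\frac1{1-\zeta}\ge\frac1{1+|\zeta|}$ for $|\zeta|<1$. For $|\alpha|>3|\beta|$ this gives $\omega'\ge-3+\frac4{1+|\beta/\alpha|}>0$. For $|\alpha|<|\beta|$ it gives $\omega'\le1-\frac4{1+|\alpha/\beta|}<0$. The number of zeros follows, and their nature follows from the identity $B'=A\omega'$ at a zero.
\end{proof}

Around each zero $\theta_*$ fix a small closed arc $I_{\theta_*}$, so that these arcs are disjoint and $A\neq0$ on each of them. From now on, $\kappa$ is small in terms of these arcs.

\begin{lemma}\label{lem:polar}
In the setting of Theorem \ref{thm:sys}, let $\eps>0$ and suppose that $|g(s_1)|^2\ge\eps e^{-s_1/8}$ for some $s_1<S$. Then $g=re^{i\theta}$ does not vanish on $[s_1,S)$, and the following holds there.
\begin{enumerate}
\item[(a)] The arc of an attracting zero is forward invariant. The angle $\theta$ crosses the endpoints of the arc of a repelling zero transversally and outwards.
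\item[(b)] Suppose that $\theta(s)\in I_{\theta_*}$ for all $s\in[s_2,S)$, where $s_2\ge s_1$. If $\theta_*$ is outgoing, then $S\le s_2+C/r(s_2)$. If $\theta_*$ is incoming, then $S=\infty$ and $s\,g(s)\to e^{i\theta_*}/|A(\theta_*)|$.
\item[(c)] If $S=\infty$, then $\theta$ eventually stays in one arc.
\end{enumerate}
\end{lemma}

\begin{proof}
Whenever $|g|^2\ge\eps e^{-s/8}$, \eqref{ode} gives $g'=q(g)+O(|g|^3)$. Then $(\log(|g|^2e^{s/8}))'\ge\frac18-C\kappa>0$, so the inequality persists on $[s_1,S)$. In polar coordinates,
\begin{equation}\label{polar}
(1/r)'=-A(\theta)+O(r),\qquad\theta'=r\big(B(\theta)+O(r)\big).
\end{equation}
Outside the interiors of the arcs, $\theta'$ has the sign of $B$ and $|\theta'|\gtrsim r$. This proves (a).

If $S=\infty$, the first equation gives $\int^\infty r\,ds=\infty$, so $\theta$ cannot remain in a gap between two arcs. Each gap can be crossed in one direction only. Since $B$ takes both signs, $\theta$ cannot go around the circle. Hence each gap is crossed at most once, which proves (c).

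In $I_{\theta_*}$, the derivative $(1/r)'$ has the sign of $-A(\theta_*)$ and is bounded away from $0$ and $\infty$. This proves (b) in the outgoing case. In the incoming case $r$ decreases, so $S=\infty$ and $r\sim1/s$ for large $s$. Since $r\to0$, the argument for (c) applies at late times with arbitrarily small arcs. Thus $\theta\to\theta_*$, and then $(1/r)'\to|A(\theta_*)|$.
\end{proof}

\begin{lemma}\label{lem:shoot}
Let $f,\gamma,\Gamma,\sigma_*$ be as in Theorem \ref{thm:scalar}{\rm(B)}.
\begin{enumerate}
\item[(a)] Let $0<\sigma_1<\sigma_*$, $u_0=\eps f$ and $s_1=\sigma_1/\eps$. For small $\eps$ we have $S>s_1$ and $g(s)=\eps\Gamma(\eps s)+O(\eps^2)$ on $[0,s_1]$. In particular, Lemma \ref{lem:polar} applies from $s_1$ on.
\item[(b)] Let $\theta_*$ be attracting or repelling. There is $\sigma_1>0$ such that for each small $\eps$ one can find $\vartheta$ for which the solution with $u_0=\eps e^{i\vartheta}f$ satisfies $r(s_1)\sim\eps$ and $\theta(s)\in I_{\theta_*}$ on $[s_1,S)$.
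\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $G(\sigma)=\eps^{-1}g(\sigma/\eps)$. As long as $G$ stays bounded, \eqref{ode} gives
\[
|G'-q(G)|\les\eps+e^{-\sigma/8\eps}.
\]
The integral of the right side over $[0,\sigma_1]$ is $O(\eps)$. Gronwall's inequality and a continuity argument prove the claim, with constants depending only on $\sigma_1$ and $\sup_{[0,\sigma_1]}|\Gamma|$. Since $\Gamma(\sigma_1)\ne0$, the hypothesis of Lemma \ref{lem:polar} holds at $s_1$ for small $\eps$.

(b) Take $\sigma_1$ small in terms of $|\gamma|$, so that (a) holds uniformly in $\vartheta$. If $\theta_*$ is attracting, choose $\vartheta=\theta_*-\arg\gamma$ and use Lemma \ref{lem:polar}(a).

If $\theta_*$ is repelling, let $\vartheta$ range over the interval $I_{\theta_*}-\arg\gamma$, and use a continuous real lift of $\theta$. Let $U_+$ be the set of $\vartheta$ for which $\theta(s)$ fails to be interior to $I_{\theta_*}$ at some $s\in[s_1,S)$, and lies to the right of $\theta_*$ at the first such time. Define $U_-$ in the same way on the left. These sets are disjoint. They are relatively open, by transversality and continuous dependence. By (a), they contain the right and the left endpoint of the interval, respectively. By connectedness, some $\vartheta$ belongs to neither.
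\end{proof}

\subsection{Proof of Theorem \ref{thm:scalar}}
(A) Apply Theorem \ref{thm:sys} with $\eps=\kappa^2$. If $S<\infty$, then \eqref{profile} and continuity give $T|u(T,0)|\ge\kappa-C\kappa^2\ge\kappa/2$.

Suppose $S=\infty$. If $|g(s)|^2<\eps e^{-s/8}$ for all $s$, we have fast decay. Otherwise Lemma \ref{lem:polar} applies. By its parts (c) and (b), the angle eventually stays in the arc of an incoming zero, and we have logarithmic decay. In that case $\delta^*(s)=O(s^{-2})$. The remaining assertions follow from \eqref{decay}, \eqref{profile} and \eqref{scat}.

(B) In the time variable $\int|\Gamma|\,d\sigma$, the equation for $\Gamma$ reads
\[
(\arg\Gamma)^{\boldsymbol\cdot}=B(\arg\Gamma),\qquad(\log|\Gamma|)^{\boldsymbol\cdot}=A(\arg\Gamma).
\]
Suppose that $\arg\gamma$ lies strictly between the two zeros adjacent to an attracting zero $\theta_*$. Then $\arg\Gamma\to\theta_*$. If $\theta_*$ is incoming, $\sigma_*=\infty$. If $\theta_*$ is outgoing, $\sigma_*<\infty$ and $|\Gamma|\to\infty$. In either case, for $\sigma_1$ close to $\sigma_*$, the angle $\arg\Gamma(\sigma_1)$ is interior to $I_{\theta_*}$. Lemmas \ref{lem:shoot}(a) and \ref{lem:polar}(a) then show that $\theta\in I_{\theta_*}$ on $[s_1,S)$ for small $\eps$.

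For (i), take the attracting incoming zero of Lemma \ref{lem:geom}, and let $\mathcal C$ be the open cone between its adjacent zeros. Lemma \ref{lem:polar}(b) gives logarithmic decay. If $|\alpha|>3|\beta|$, there is only one other zero, so $\mathcal C$ is the complement of a ray.

For (ii), Lemma \ref{lem:geom} shows that every $\gamma$ off the three incoming rays is attracted to an outgoing zero. By Lemmas \ref{lem:shoot}(a) and \ref{lem:polar}(b),
\[
\sigma_1\le\liminf_{\eps\to0}\eps S\le\limsup_{\eps\to0}\eps S\le\sigma_1+C/|\Gamma(\sigma_1)|.
\]
Now let $\sigma_1\uparrow\sigma_*$. The last assertion follows from Lemma \ref{lem:shoot}(b), applied to each incoming zero, and from Lemma \ref{lem:polar}(b). \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
The function $B$ changes sign at some zero and also at its antipode. One of these two zeros is outgoing. Fix a Schwartz function $f$ with nonzero mean and $\|f\|_\Sigma=1$. Lemmas \ref{lem:shoot}(b) and \ref{lem:polar}(b) give escaping solutions with data $\eps e^{i\vartheta}f$ and $S\sim1/\eps$.

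Put $T=e^S$, $\Lambda^2=(T-1)/t_0$ and
\[
u^\Lambda(t,x)=\Lambda^2u\big(1+\Lambda^2(t-1),\Lambda x\big).
\]
The data of $u^\Lambda$ have $L^1$ norm $O(\eps)$. Since $\hat f\in L^2\cap L^\infty$, their squared $H^{-1}$ norm is $O(\eps^2\log\Lambda)=O(\eps)$. On the other hand, \eqref{profile} gives, as $\eps\to0$,
\[
t_0\,e^{-i|x|^2/2t_0}\,u^\Lambda(1+t_0,x)=g(S)+O(\kappa^2)+o(1)\qquad\text{for }|x|^2\le t_0.
\]
Since $|g(S)|=\kappa$, these functions do not tend to $0$ in $\mathcal D'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shg}]
The system for $(u_1,u_2,\bar u_1,\bar u_2)$ satisfies \eqref{H1}, because $m_2\notin\{m_1,2m_1\}$. The cubic masses in \eqref{H2} are $\pm m_1$ and $\pm m_2$, so \eqref{H2} holds as well. The reduced vector field is
\[
q_1=-ia\,\bar g_1g_2,\qquad q_2=-ib\,g_1^2,\qquad a=\frac{m_1}{m_2-m_1}>0,\quad b=\frac{m_2}{2m_1}>0.
\]
It conserves the positive definite form $H=b|g_1|^2+a|g_2|^2$. As long as $|g|\les\eps$, \eqref{ode} gives $|H'|\les\eps^4+\eps^3e^{-s/8}$. By continuity, $|g|\les\eps$ for $s\le c\eps^{-2}$, and \eqref{decay} concludes the proof.
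\end{proof}

\end{document}
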